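# Limit laws and clustering for the discrepancy of $n^2\alpha$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $D_N$ be the discrepancy of the fractional parts of $n^2\alpha$, $n\le N$, where $\alpha$ is random with an absolutely continuous law. The empirical process of these points converges in the uniform norm to a continuous, non-Gaussian process. In particular, $\sqrt N D_N$ has a limit distribution, and we find its exact tail. Plotted against $\log N$, the large values of $\sqrt N D_N$ converge to a cluster Poisson process, and their running maximum has a Fréchet limit. The logarithm lost in the Erdős–Turán inequality is recovered from the quadratic characters in the transformation law of the theta function.

## 1. Introduction

A uniformly distributed sequence can be examined like a statistical sample, with the discrepancy in the role of the Kolmogorov–Smirnov statistic. For independent observations, Donsker's theorem gives a limit law at the scale $N^{-1/2}$. The fractional parts of $n^2\alpha$ are driven by the single random number $\alpha$. Does their discrepancy
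$$D_N=\sup_{0\le y<y'\le1}\Big|\frac1N\#\big\{n\le N:\{n^2\alpha\}\in[y,y')\big\}-(y'-y)\Big|$$
have a limit law at that scale, and how do its large values occur?

For the linear sequence $n\alpha$, the behaviour of the discrepancy in measure was determined by Kesten [16]; see [7] for later developments. For squares, the literature provides almost sure bounds. Baker's theorem [3] gives $\sqrt ND_N=O((\log N)^{3/2+\varepsilon})$, and the work of Fiedler, Jurkat and Körner [9] gives $\sqrt ND_N=\Omega((\log N)^{1/4})$. See [1, 2] for discussion.

A single theta sum $S_N(\alpha)=\sum_{n\le N}e^{2\pi in^2\alpha}$ is much better understood. Its limit law was found by Jurkat and van Horne [15] and Marklof [17]. Process versions appear in [5, 6], and sums in several variables are treated in [10]. The discrepancy, however, is the oscillation of a Fourier series with coefficients proportional to $S_N(h\alpha)/h$. Every $S_N(h\alpha)$ has typical size $\sqrt N$, so the Erdős–Turán inequality bounds the mean of $\sqrt ND_N$ only by $O(\log N)$. We know of no published limit law for $D_N$.

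We prove a Donsker theorem for $n^2\alpha$ (Theorem 2.1). It implies that
$$\sqrt ND_N\Rightarrow\mathcal D\qquad\text{and}\qquad\int_0^1D_N\,d\alpha\sim\frac{\mathsf E\mathcal D}{\sqrt N}$$
for a non-degenerate random variable $\mathcal D$. We then show that the exceedances of $\sqrt ND_N$ converge to a cluster Poisson process (Theorem 3.1). Each cluster comes from one good rational approximation to $\alpha$, and its shape is a random series of Gauss sums. This shape determines the constants in
$$\mathsf P[\mathcal D>\ell]\sim\kappa_0\ell^{-4},\qquad \mathsf P\Big[\max_{n\le N}\sqrt nD_n\le\ell(\log N)^{1/4}\Big]\to\exp(-\kappa_1\ell^{-4}).$$

The main step is a bound on the high frequencies that is uniform in $N$ (Proposition 2.1). A product of four theta functions with frequencies $h_1,\dots,h_4$ transforms with a quadratic character, and away from the cusps it averages to zero unless $h_1h_2h_3h_4$ is a square. This permits a moment argument like the one Montgomery and Vaughan [18] used for maxima of character sums; compare also [13]. Frequencies of the size of a power of $N$ are handled by a theorem of Browning and Heath-Brown [4] on quadrics. We analyze exceedances one excursion at a time, a technique used for regenerative processes by Rootzén [20] and for Markov chains by Resnick and Zeber [19].

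### 1.1. Notation and conventions

| Symbol | Meaning |
|---|---|
| $e(x)$, $\psi(x)$ | $e^{2\pi ix}$ and $\{x\}-1/2$. |
| $S_x(\alpha)$ | $\sum_{1\le n\le x}e(n^2\alpha)$, for real $x\ge0$. |
| $\theta(z)$ | $\sum_{n\in\mathbb Z}e(n^2z)$, for $z$ in the upper half-plane $\mathbb H$. |
| $h\sim H$ | $H\le h<2H$. |
| $\operatorname{osc}f$ | $\sup f-\inf f$. |
| $V_Q$ | the pairs $(a,q)$ modulo $Q$ with $\gcd(a,q,Q)=1$. |
| $\epsilon_x$ | the unit mass at $x$. |
| $\mathrm{PRM}(\mu)$ | Poisson random measure with mean measure $\mu$. |
| $\nu_4$ | the measure on $(0,\infty]$ with $\nu_4(\ell,\infty]=\ell^{-4}$. |

Fractions $a/q$ are reduced, with $q\ge1$. Under $\mathsf P$, the variable $\alpha$ is uniform on $[0,1]$. Under $\mathsf P_\lambda$, it has an arbitrary absolutely continuous law $\lambda$ on $[0,1]$. Events of small $\mathsf P$-probability have uniformly small $\mathsf P_\lambda$-probability, so error terms need only be estimated under $\mathsf P$.

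We use the weak $L^4$ norm
$$\|F\|_*=\sup_A\mathsf P(A)^{-3/4}\,\mathsf E\big[|F|\mathbf 1_A\big].$$
It satisfies Minkowski's inequality, $\|F\|_1\le\|F\|_*\le\|F\|_4$, and $\|F\|_*^4\asymp\sup_\ell\ell^4\mathsf P[|F|>\ell]$.

The symbol $\Rightarrow$ denotes weak convergence. Random measures carry the vague topology. For bounded random functions, we mean convergence of the (outer) expectations of all bounded functionals that are Lipschitz in the uniform norm [23, Sections 1.5 and 1.12].

Let $B\ge1$, let $C\subset[-B,B]^2$ be convex, and let $v\in V_Q$. Möbius inversion gives, with an absolute implied constant,
$$\#\{\text{primitive }(a,q)\in C\cap\mathbb Z^2:(a,q)\equiv v\bmod Q\}=\frac{6\operatorname{area}(C)}{\pi^2|V_Q|}+O(B\log2B).\tag{1.1}$$

## 2. Theta sums and low-frequency approximation

Put $\Delta_x(y)=\sum_{1\le n\le x}\psi(n^2\alpha-y)$. For $0\le y\le1$,
$$\#\{n\le x:\{n^2\alpha\}<y\}-\lfloor x\rfloor y=\Delta_x(y)-\Delta_x(0),\tag{2.1}$$
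so $ND_N=\operatorname{osc}\Delta_N$. The part of the Fourier series of $\Delta_x$ belonging to a finite set $\mathcal H\subset\mathbb N$ is
$$\Delta_x^{\mathcal H}(y)=-\frac1\pi\operatorname{Im}\sum_{h\in\mathcal H}\frac{e(-hy)}hS_x(h\alpha).$$
A superscript $H$ always stands for $\mathcal H=\{h:h<H\}$, with $H$ a power of $2$.

### 2.1. Height and theta functions

For $z\in\mathbb H$ and a non-zero integer vector $(a,q)$, let
$$Y(z;a,q)=\frac{\operatorname{Im}z}{|qz-a|^2},\qquad Y(z)=\max_{(a,q)\ne0}Y(z;a,q),\qquad Y_L(\alpha)=Y(\alpha+iL^{-2}).$$
The height $Y(z)$ is invariant under $\mathrm{SL}_2(\mathbb Z)$ and is at least $\sqrt3/2$. For non-proportional vectors we have $|qz-a|\,|q'z-a'|\ge\operatorname{Im}z$, that is,
$$Y(z;a,q)\,Y(z;a',q')\le1.\tag{2.2}$$
Hence a primitive vector with $Y(z;a,q)>1$ is unique up to sign and attains the maximum.

We need two classical results. First, if $a/q$ is a convergent of $\alpha$, possibly equal to $\alpha$, then
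$$\sum_{1\le n\le L}e(\alpha n^2+\beta n)\ll Lq^{-1/2}+q^{1/2},\tag{2.3}$$
uniformly in $\beta\in\mathbb R$; see [11] and [9].

Second, $\theta$ is a holomorphic modular form of weight $1/2$ on $\Gamma_0(4)$. For $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in\Gamma_0(4)$, the factor $j(\gamma,z)=\theta(\gamma z)/\theta(z)$ satisfies $j^2=\pm(cz+d)$, with the plus sign when $d\equiv1\bmod4$. Moreover [21, Section 1],
$$\theta(h\gamma z)=\chi_h(d)\,j(\gamma,z)\,\theta(hz),\qquad\gamma\in\Gamma_0(4h).\tag{2.4}$$
Here $\chi_h=\big(\frac{4h}{\cdot}\big)$ is a real character modulo $4h$, non-principal unless $h$ is a square.

**Lemma 2.1.** *Let $L\ge1$ and $h\in\mathbb N$.*

*(a) We have $Y(hz)\le hY(z)$, $Y_L(h\alpha)\le h^2Y_L(\alpha)$, and $\mathsf P[Y_L(h\alpha)>u]\le2/u$ for $u>0$.*

*(b) If $0\le x'-x\le L$, then $|S_{x'}(\alpha)-S_x(\alpha)|\ll L^{1/2}Y_L(\alpha)^{1/4}$.*

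*(c) We have $(\operatorname{Im}z)^{1/4}|\theta(z)|\ll Y(z)^{1/4}$.*

*Proof.* (a) The first two bounds follow on replacing $(a,q)$ by $(a,hq)$. For the third we may take $u\ge1$, and also $h=1$, since $h\alpha$ is uniform modulo $1$. The event then requires $\operatorname{dist}(q\alpha,\mathbb Z)<1/(L\sqrt u)$ for some $1\le q<L/\sqrt u$.

(b) By continuity, assume that $\alpha$ is irrational. Let $q\le L<q'$ be consecutive convergent denominators. Applying (2.3) to both, we bound the increment by $O(L^{1/2}\min(L/q,q'/L)^{1/2})$. On the other hand, $1/Y_L(\alpha)\le(q/L)^2+(L/q')^2$.

(c) Write $z=\gamma w$ with $\gamma\in\mathrm{SL}_2(\mathbb Z)$ and $w$ in the standard fundamental domain, so that $\operatorname{Im}w=Y(z)$. Holomorphy at the cusps of $\Gamma_0(4)$ gives $|cw+d|^{-1/2}|\theta(\gamma w)|\ll1$. ∎

### 2.2. High frequencies

Lemma 2.1 and the triangle inequality give part (a) of the next result with $\delta=0$. The power saving is what allows us to sum over dyadic blocks.

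**Proposition 2.1.** *There is an absolute constant $\delta>0$ such that the following hold for all integers $1\le H\le N$.*

*(a) For any complex numbers $b_h$ with $|b_h|\le1$,*
$$\Big\|\sup_{x\le N}\sup_y\Big|\sum_{h\sim H}b_he(hy)S_x(h\alpha)\Big|\Big\|_*\ll N^{1/2}H^{1-\delta}.$$

*(b) If $H$ is a power of $2$, then*
$$\Big\|\sup_{x\le N}\sup_y|\Delta_x(y)-\Delta_x^H(y)|\Big\|_*\ll N^{1/2}H^{-\delta}.$$

The proof is deferred to Section 4. Taking $H=1$ in (b) gives
$$\sup_N\|\sqrt ND_N\|_*<\infty.\tag{2.5}$$

### 2.3. Convergence of the empirical process

For finitely many frequencies, we use the method of Marklof [17] on a congruence cover. Let $\mathrm{Mp}$ be the metaplectic group. Its elements are pairs $\tilde g=(g,\phi)$, where $g\in\mathrm{SL}_2(\mathbb R)$ and $\phi$ is a holomorphic square root of $cw+d$ on $\mathbb H$. The product is
$$(g,\phi)(g',\phi')=\big(gg',\,\phi(g'w)\phi'(w)\big).$$
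For $4\mid Q$, the pairs $\tilde\gamma=(\gamma,j(\gamma,\cdot))$ with $\gamma\in\Gamma_1(Q)$ form a lattice $\Lambda_Q$. Define
$$\Theta_h(\tilde g,w)=\phi(w)^{-1}\theta(h\,gw).$$
If $4h\mid Q$, then (2.4) gives
$$\Theta_h(\tilde\gamma\tilde g,w)=\chi_h(d)\,\Theta_h(\tilde g,w),\qquad\gamma\in\Gamma_0(Q),\ d\equiv1\bmod4.\tag{2.6}$$
In particular, $\Theta_h(\cdot,w)$ is a continuous function on $\Lambda_Q\backslash\mathrm{Mp}$.

Put $\tilde g_{\alpha,N}=\big(\left(\begin{smallmatrix}1/N&N\alpha\\0&N\end{smallmatrix}\right),N^{1/2}\big)$. Expanding horocycles equidistribute: under $\mathsf P_\lambda$, the law of $\Lambda_Q\tilde g_{\alpha,N}$ converges to the invariant probability measure as $N\to\infty$. This is the standard consequence of Howe–Moore mixing [8, 17], which applies because $\mathrm{Mp}$ is a connected simple Lie group with finite centre.

**Proposition 2.2.** *There are continuous complex processes $Z_1,Z_2,\dots$ on $[0,1]$, with joint law independent of $\lambda$, such that for every finite $\mathcal H$, under $\mathsf P_\lambda$,*
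$$\big(N^{-1/2}S_{tN}(h\alpha)\big)_{h\in\mathcal H}\Rightarrow\big(Z_h(t)\big)_{h\in\mathcal H}$$
*in the uniform norm. For every completely multiplicative $\chi:\mathbb N\to\{\pm1\}$, the sequences $(\chi(h)Z_h)$ and $(Z_h)$ have the same law.*

*Proof.* Take $Q$ divisible by $8h$ for all $h\in\mathcal H$. For a function $f$ on $(0,\infty)$, let
$$A_{N,h}(f)=N^{-1/2}\sum_{n\ge1}f(n/N)e(hn^2\alpha).$$
When $f(u)=e^{-2\pi su^2}$ with $s>0$, we have $2A_{N,h}(f)=\Theta_h(\tilde g_{\alpha,N},is/h)-N^{-1/2}$. Equidistribution therefore gives joint convergence of finitely many $A_{N,h}(f)$, for $f$ in the span of these Gaussians.

That span is dense in $L^2(0,\infty)$, by uniqueness of Laplace transforms. For $f$ in the span, orthogonality gives
$$\mathsf E\big|A_{N,h}(f)-N^{-1/2}S_{tN}(h\alpha)\big|^2\to\|f-\mathbf 1_{(0,t]}\|_2^2.$$
Since the Prokhorov metric is complete, the finite-dimensional distributions converge, and their limits do not depend on $\lambda$.

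By Lemma 2.1, for $N\ge1/\varepsilon$,
$$\Big\|\sup_{|t-t'|\le\varepsilon}N^{-1/2}|S_{tN}(h\alpha)-S_{t'N}(h\alpha)|\Big\|_*\ll\varepsilon^{1/2}.$$
This asymptotic equicontinuity gives convergence in the uniform norm to a continuous limit. The limits are consistent as $\mathcal H$ increases.

Finally, quadratic reciprocity and the Chinese remainder theorem provide $d\equiv1\bmod4$, coprime to $Q$, with $\chi_h(d)=\chi(h)$ for all $h\in\mathcal H$. Choose $\gamma\in\Gamma_0(Q)$ with lower right entry $d$. Then $\tilde\gamma$ normalizes $\Lambda_Q$, so left multiplication by $\tilde\gamma$ preserves the invariant measure. By (2.6), the symmetry holds for the limits of the $A_{N,h}(f)$, and it passes to the $Z_h$ by the approximation above. ∎

Define
$$X^{\mathcal H}(t,y)=-\frac1\pi\operatorname{Im}\sum_{h\in\mathcal H}\frac{e(-hy)}hZ_h(t).$$

**Theorem 2.1.** *Almost surely, $X^H$ converges uniformly on $[0,1]^2$ to a continuous process $X$ as $H\to\infty$. For every absolutely continuous $\lambda$, under $\mathsf P_\lambda$,*
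$$N^{-1/2}\Big(\#\{n\le tN:\{n^2\alpha\}<y\}-\lfloor tN\rfloor y\Big)\Rightarrow X(t,y)-X(t,0)$$
*in the uniform norm on $[0,1]^2$. In particular,*
$$\sqrt ND_N\Rightarrow\mathcal D:=\operatorname{osc}X(1,\cdot).$$
*If $\lambda$ has a bounded density, the moments of $\sqrt ND_N$ of every order $0<p<4$ converge to those of $\mathcal D$.*

*Proof.* Proposition 2.2 gives $N^{-1/2}\Delta^{\mathcal H}_{tN}(y)\Rightarrow X^{\mathcal H}(t,y)$. By Proposition 2.1(a) and the portmanteau theorem, $\|\sup|X^{2H}-X^H|\|_*\ll H^{-\delta}$. This is summable over powers of $2$, so $X$ exists and
$$\big\|\sup|X-X^H|\big\|_*\ll H^{-\delta}.\tag{2.7}$$
Proposition 2.1(b) shows that, for every $\varepsilon>0$,
$$\lim_{H\to\infty}\limsup_{N\to\infty}\mathsf P_\lambda\Big[\sup_{x\le N}\sup_y|\Delta_x-\Delta_x^H|>\varepsilon\sqrt N\Big]=0.$$
The converging together theorem now yields $N^{-1/2}\Delta_{tN}(y)\Rightarrow X(t,y)$, and we apply (2.1). The uniform integrability needed for the moments follows from (2.5). ∎

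## 3. Clustering of large discrepancies

For $x\ge1$, let
$$R(x)=x^{-1/2}\operatorname{osc}\Delta_x,\qquad R^{\mathcal H}(x)=x^{-1/2}\operatorname{osc}\Delta_x^{\mathcal H},$$
so that $R(N)=\sqrt ND_N$. We first describe the large values of $R^{\mathcal H}$ and then restore the remaining frequencies. In Sections 3.1–3.3, the finite set $\mathcal H$ is fixed, and $Q$ is a multiple of $4h$ for every $h\in\mathcal H$. Implied constants in these sections may depend on both.

### 3.1. The shape of an excursion

Define the normalized Gauss sums and Fresnel integrals
$$G_h(a,q)=q^{-1/2}\sum_{n=1}^qe(han^2/q),\qquad\Phi_h(s)=s^{-1/2}\int_0^se(hu^2)\,du.$$
They satisfy $|G_h|\le\sqrt{2h}$ and $\Phi_h(s)\ll\min(s^{1/2},s^{-1/2})$.

**Lemma 3.1.** *Up to one common sign, the vector $(G_h(a,q))_{h\in\mathcal H}$ depends only on $(a,q)$ modulo $Q$.*

*Proof.* Let $(\gamma,\phi)\in\mathrm{Mp}$, where $\gamma\in\mathrm{SL}_2(\mathbb Z)$ has first column $(a,q)$. Since $\theta(hz)$ is holomorphic at the cusps, $\Theta_h((\gamma,\phi),w)$ has a limit as $\operatorname{Im}w\to\infty$. Along $w=-d/q+iu$ we have $\gamma w=a/q+i/(q^2u)$. Splitting the theta series into classes modulo $q$ shows that the limit is $\pm(2ih)^{-1/2}G_h(a,q)$. The sign depends on $\phi$ but not on $h$.

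Suppose that $\gamma'\in\mathrm{SL}_2(\mathbb Z)$ has first column $(a',q')\equiv(a,q)$. After adding a multiple of that column to the second, we have $\gamma'\equiv\gamma\bmod Q$. Then $\gamma'\gamma^{-1}\in\Gamma_1(Q)$, and (2.6) shows that the two vectors of limits agree up to sign. ∎

Choose a class in $V_Q$ uniformly, take the corresponding vector of Gauss sums, and attach an independent fair sign. The resulting laws are consistent as $\mathcal H$ and $Q$ increase, so they define a random sequence $(G_h)_{h\ge1}$. Set
$$\mathcal L^{\mathcal H}(s,y)=-\frac1\pi\operatorname{Im}\sum_{h\in\mathcal H}\frac{e(-hy)}hG_h\Phi_h(s),\qquad\xi^{\mathcal H}(s)=\operatorname{osc}\mathcal L^{\mathcal H}(s,\cdot).\tag{3.1}$$
The sign does not affect $\xi^{\mathcal H}$. We write $\xi_v^{\mathcal H}$ for the function belonging to the class $v$.

To a fraction $a/q$ with $\beta=\alpha-a/q\ne0$, attach an amplitude, a rescaled length and a mark:
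$$r=(q^2|\beta|)^{-1/4},\qquad s=x|\beta|^{1/2},\qquad v=(a\operatorname{sgn}\beta,\,q)\bmod Q.$$
In these coordinates,
$$Y(\alpha+ix^{-2};a,q)=\frac{r^4}{s^2+s^{-2}}.\tag{3.2}$$

**Lemma 3.2.** *There is a constant $C_0$ such that, for $x\ge1$ and $s>0$,*
$$R^{\mathcal H}(x)^4\le C_0Y_x(\alpha),\qquad\xi_v^{\mathcal H}(s)^4\le\frac{C_0}{s^2+s^{-2}}.\tag{3.3}$$
*Moreover, for every $a/q\ne\alpha$,*
$$R^{\mathcal H}(x)=r\,\xi_v^{\mathcal H}(s)+O\Big(\frac{1+s^2}{r\sqrt s}\Big).\tag{3.4}$$

*Proof.* Lemma 2.1 and the bounds on $G_h$ and $\Phi_h$ give (3.3).

For (3.4), we may assume $\beta>0$. Indeed, replacing $(\alpha,a)$ by $(-\alpha,-a)$ conjugates every $S_x(h\alpha)$ and leaves $R^{\mathcal H}$ unchanged. By periodicity and (2.3),
$$S_u(ha/q)=uq^{-1/2}G_h(a,q)+O(\sqrt{hq})$$
for all $u\ge0$. Partial summation gives
$$S_x(h\alpha)=q^{-1/2}G_h(a,q)\int_0^xe(h\beta u^2)\,du+O\big(\sqrt q\,(1+s^2)\big).$$
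After division by $\sqrt x$, the main term is $rG_h(a,q)\Phi_h(s)$, and $\sqrt{q/x}=1/(r\sqrt s)$. ∎

### 3.2. Poisson approximation

The next result is a form of the Doeblin–Iosifescu Poisson law for large partial quotients [14], with congruence classes as marks. Its proof shows that the count of good approximations starts afresh after each one.

**Proposition 3.1.** *Under $\mathsf P_\lambda$, as $T\to\infty$,*
$$\sum_{a/q}\epsilon_{(T^{-1}\log q,\ Tq^2(\alpha-a/q),\ (a,q)\bmod Q)}\Rightarrow\mathrm{PRM}\big(6\pi^{-2}\,\mathrm{Leb}\times\mathrm{Leb}\times\mathrm{unif}\big)$$
*on $[0,\infty)\times\mathbb R\times V_Q$, where $\mathrm{unif}$ is the uniform probability measure.*

*Proof.* Write $t(q)=T^{-1}\log q$. Consider boxes $\mathcal B=A\times U\times\{v\}$, where $A\subset[0,\infty)$ and $U\subset[-K,K]$ are bounded intervals of positive length. Put $c(\mathcal B)=6|U|/(\pi^2|V_Q|)$. A fraction $a/q$ in the class $v$ contributes to $\mathcal B$ exactly when $t(q)\in A$ and $\alpha$ lies in
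$$I=a/q+U/(Tq^2).$$

*A local count.* Fix $a/q$ and an interval $J$ lying within $2q^{-2}$ of $a/q$. Complete $(a,q)$ to a basis of $\mathbb Z^2$ by a vector $(a^*,q^*)$ with $0\le q^*<q$. For $B\ge q$, the triangle
$$\{(a',q'):0<q'\le B,\ a'/q'\in J\}$$
has area $|J|B^2/2$, and its points have coordinates at most $3B/q$ in absolute value in this basis. By (1.1), it contains
$$\frac{3|J|B^2}{\pi^2|V_Q|}+O\Big(\frac Bq\log\frac{2B}q\Big)$$
primitive points of each class. Let $f\ge0$ have bounded variation and bounded support. Partial summation gives
$$\sum_{\substack{a'/q'\in J,\ q'>B\\(a',q')\equiv v'}}\frac{f(t(q'))}{Tq'^2}=\frac{6|J|}{\pi^2|V_Q|}\int_{t(B)}^\infty f+O_f\Big(\frac{\log(2B/q)}{TqB}\Big).\tag{3.5}$$

*From one approximation to a later one.* Let $I$ belong to $a/q$ and $\mathcal B$. Let $I'$ belong to a different fraction $a'/q'$ and a box $\mathcal B'$, with $q'\ge q$. If $I'$ meets $I$, then $1/(qq')\le2K/(Tq^2)$. Hence $q'>B:=Tq/(3K)$. For every $q'>B$, the interval $I'$ lies within $O(T^{-2}|I|)$ of $a'/q'$. Applying (3.5) to $I$, enlarged or shrunk by this amount, we obtain
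$$\sum_{I'}|I'|f(t(q'))=|I|\Big(c(\mathcal B')\int_{t(q)}^\infty f+O\Big(\frac{\log T}T\Big)\Big).\tag{3.6}$$
This is uniform in $a/q$. It holds both for the sum over the $I'$ meeting $I$ and for the sum over the $I'$ contained in $I$.

*The first approximation.* Fix an interval $I_0\subset[0,1]$. The intervals $I'$ that meet $I_0$ and have $q'\le T$ have total length $O(T^{-1}\log T)$. For the others, use (3.5) with $a/q=0/1$ and $B=T$. This proves (3.6) with $I_0$ in place of $I$ and $0$ in place of $t(q)$.

*Moments.* Let $\lambda$ be uniform on $I_0$. Count the $k$-tuples of fractions with $q_1<\dots<q_k$ whose $i$th member contributes to $\mathcal B_i$. The expected count is
$$|I_0|^{-1}\sum|I_0\cap I_1\cap\dots\cap I_k|\prod_i\mathbf 1_{A_i}(t(q_i)).$$
For a lower bound, keep only nested chains. For an upper bound, replace the length of the intersection by $|I_k|$ and sum over all chains in which consecutive intervals meet. Apply (3.6) successively to $I_k,\dots,I_1$. Both bounds converge to
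$$\int_{t_1<\dots<t_k}\prod_ic(\mathcal B_i)\mathbf 1_{A_i}(t_i)\,dt_1\cdots dt_k.$$

For large $T$, distinct contributing fractions have distinct denominators. Summing over orderings shows that the joint factorial moments of counts in disjoint boxes converge to those of independent Poisson variables with means $c(\mathcal B)|A|$. This proves the result for $\lambda$ uniform on $I_0$. Finite mixtures of such laws are dense, in total variation, among absolutely continuous laws. ∎

### 3.3. Finitely many frequencies

Let
$$\sum_k\epsilon_{(t_k,r_k)}\sim\mathrm{PRM}\big(12\pi^{-2}\,\mathrm{Leb}\times\nu_4\big)$$
on $\mathbb E=[0,\infty)\times(0,\infty]$. Attach to each point an independent copy of $(G_h)$, and let $\xi_k^{\mathcal H}$ be the corresponding function (3.1). Discarding mass with second coordinate $0$, define random measures on $\mathbb E$ by
$$\eta_T^{\mathcal H}=\sum_{N\ge1}\frac1N\epsilon_{(T^{-1}\log N,\ T^{-1/4}R^{\mathcal H}(N))},\qquad\eta^{\mathcal H}=\sum_k\int_0^\infty\epsilon_{(t_k,\ r_k\xi_k^{\mathcal H}(s))}\frac{ds}s.$$
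The weight $1/N$ measures duration on the logarithmic time scale. Put
$$\kappa_0^{\mathcal H}=\frac{12}{\pi^2}\mathsf E\int_0^\infty\xi^{\mathcal H}(s)^4\frac{ds}s,\qquad\kappa_1^{\mathcal H}=\frac{12}{\pi^2}\mathsf E\sup_{s>0}\xi^{\mathcal H}(s)^4.$$

**Proposition 3.2.** *(a) Under $\mathsf P_\lambda$, we have $\eta_T^{\mathcal H}\Rightarrow\eta^{\mathcal H}$ as $T\to\infty$.*

*(b) For $\ell>0$, we have $\mathsf P_\lambda[\max_{N\le e^T}R^{\mathcal H}(N)\le\ell T^{1/4}]\to\exp(-\kappa_1^{\mathcal H}\ell^{-4})$.*

*(c) As $\ell\to\infty$, we have $\ell^4\,\mathsf P[\operatorname{osc}X^{\mathcal H}(1,\cdot)>\ell]\to\kappa_0^{\mathcal H}$.*

*Proof.* (a) Let $f\ge0$ be continuous on $\mathbb E$ and supported in $[0,t_0]\times[2\varepsilon,\infty]$. Put $K=C_0\varepsilon^{-4}$ and take $T>K$. For each fraction write $t=T^{-1}\log q$ and $u=Tq^2\beta$, so that $T^{-1/4}r=|u|^{-1/4}$. Define its *excursion* to be the set of $x$ for which
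$$|u|(s^2+s^{-2})<K.$$
By (3.2) and (2.2), the excursions are disjoint and cover $\{x\ge1:Y_x(\alpha)>T/K\}$. By (3.3), outside their union we have $R^{\mathcal H}(x)\le\varepsilon T^{1/4}$. Likewise, $|u|^{-1/4}\xi_v^{\mathcal H}(s)\le\varepsilon$ outside the excursion of $a/q$. Since $x>q$ on that excursion, only fractions with $t\le t_0$ and $|u|\le K$ matter.

By Proposition 3.1, outside an event of arbitrarily small probability, the number of these fractions is bounded and their values of $|u|$ are bounded away from $0$. On their excursions, $s$ then stays in a fixed compact subset of $(0,\infty)$. Using (3.4) and $x=sq(T/|u|)^{1/2}$, we find that
$$T^{-1}\log x=t+O\Big(\frac{\log T}T\Big),\qquad T^{-1/4}R^{\mathcal H}(x)=|u|^{-1/4}\xi_v^{\mathcal H}(s)+O(T^{-1/2}).\tag{3.7}$$
Integer values $x=N$ give a grid in $s$ of mesh $|\beta|^{1/2}\le(K/T)^{1/2}$, and $1/N=|\beta|^{1/2}/s$. Therefore
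$$\eta_T^{\mathcal H}(f)-\sum_{a/q}\int_0^\infty f\big(t,|u|^{-1/4}\xi_v^{\mathcal H}(s)\big)\frac{ds}s\to0$$
in probability. As a function of $(t,u,v)$, the integral has compact support and is continuous for $u\ne0$. Apply Proposition 3.1 and the continuous mapping theorem. In the limit, the points $(t,|u|^{-1/4})$ have mean measure $12\pi^{-2}\mathrm{Leb}\times\nu_4$, and the marks $v$ are independent and uniform. Hence $\eta_T^{\mathcal H}(f)\Rightarrow\eta^{\mathcal H}(f)$, which proves (a).

(b) Use the same excursions, with $t_0=1$ and $2\varepsilon<\ell$. The limiting process has no point with $t=1$. Thus (3.7) gives
$$2\varepsilon\vee T^{-1/4}\max_{N\le e^T}R^{\mathcal H}(N)\Rightarrow2\varepsilon\vee\sup_{t_k\le1}r_k\sup_s\xi_k^{\mathcal H}(s).$$
The number of terms on the right that exceed $\ell$ is Poisson with mean $\kappa_1^{\mathcal H}\ell^{-4}$.

(c) Take $x=N$ and work under $\mathsf P$. Let $\rho_v(s)\in(0,\infty]$ be measurable functions with $\rho_v(s)^4\ge s^2+s^{-2}$. By (3.2) and (2.2), at most one fraction satisfies $r>\rho_v(s)$. This condition reads $q<N/(s\rho_v(s)^2)$, and $|d\beta|=2s\,ds/N^2$.

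For each sign of $\beta$, the number of fractions in $[0,1]$ with mark $v$ and $q<B$ is $O(B^2)$. By (1.1), it is asymptotic to $3B^2/(\pi^2|V_Q|)$. Dominated convergence gives
$$\lim_{N\to\infty}\mathsf P[\,r>\rho_v(s)\text{ for some }a/q\,]=\frac{12}{\pi^2|V_Q|}\sum_v\int_0^\infty\rho_v(s)^{-4}\frac{ds}s.\tag{3.8}$$

Fix $K>1$ and let $\ell$ be large. If $R^{\mathcal H}(N)>\ell$, then some fraction has $r^4>C_0^{-1}\ell^4(s^2+s^{-2})$. By (3.8), the limiting probability that this happens with $s\notin[1/K,K]$ is $O(\ell^{-4}K^{-2})$.

For $s\in[1/K,K]$, either of the inequalities $R^{\mathcal H}(N)>\ell$ and $r\xi_v^{\mathcal H}(s)>\ell-1$ forces $r\gg\ell$ for the fraction concerned. The error in (3.4) is then less than $1$. Apply (3.8) with $\rho_v=(\ell\pm1)/\xi_v^{\mathcal H}$ on $[1/K,K]$ and $\rho_v=\infty$ elsewhere. Let $\ell\to\infty$ and then $K\to\infty$. It follows that both the upper and lower limits in $N$ of $\ell^4\mathsf P[R^{\mathcal H}(N)>\ell]$ tend to $\kappa_0^{\mathcal H}$. Since $R^{\mathcal H}(N)\Rightarrow\operatorname{osc}X^{\mathcal H}(1,\cdot)$, the portmanteau theorem gives (c). ∎

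### 3.4. The full cluster process

Implied constants no longer depend on $\mathcal H$. We need a moment bound for the cluster shape. As in [19, Proposition 2.2], such a bound can be read off from a tail bound for the process itself.

**Proposition 3.3.** *Almost surely, $\mathcal L^H$ converges uniformly on $(0,\infty)\times[0,1]$ to a limit $\mathcal L$ as $H\to\infty$. The function $\xi(s)=\operatorname{osc}\mathcal L(s,\cdot)$ satisfies*
$$\mathsf E\sup_s|\xi(s)-\xi^H(s)|^4+\mathsf E\int_0^\infty|\xi(s)-\xi^H(s)|^4\frac{ds}s\ll H^{-4\delta}.\tag{3.9}$$
*The constants*
$$\kappa_0=\frac{12}{\pi^2}\mathsf E\int_0^\infty\xi(s)^4\frac{ds}s,\qquad\kappa_1=\frac{12}{\pi^2}\mathsf E\sup_{s>0}\xi(s)^4$$
*are finite and positive, and they are the limits of $\kappa_0^H$ and $\kappa_1^H$.*

*Proof.* Take $\mathcal H=\{h\sim H\}$. Cover $[H,e^T]$ by $O(T)$ dyadic intervals and apply Proposition 2.1(a) on each. The values with $N<H$ are bounded independently of $T$. Hence
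$$\limsup_{T\to\infty}\mathsf P\Big[\max_{N\le e^T}R^{\mathcal H}(N)>\ell T^{1/4}\Big]\ll\ell^{-4}H^{-4\delta}.$$
Comparing with Proposition 3.2(b) and letting $\ell\to\infty$, we obtain $\kappa_1^{\mathcal H}\ll H^{-4\delta}$. Similarly, (2.7) and Proposition 3.2(c) give $\kappa_0^{\mathcal H}\ll H^{-4\delta}$.

The function $\mathcal L^{\mathcal H}(s,\cdot)$ has mean zero, so its supremum norm is at most $\xi^{\mathcal H}(s)$. Summing over dyadic blocks proves the uniform convergence and (3.9), and hence the convergence and finiteness of the constants. For positivity, the first Fourier coefficient gives $\xi(s)\ge|G_1\Phi_1(s)|/(2\pi)$, and $|G_1(a,q)|=1$ for odd $q$. ∎

Let $\xi_k=\lim_H\xi_k^H$. These are independent copies of $\xi$, independent of the points $(t_k,r_k)$.

**Theorem 3.1.** *Let $\alpha$ have any absolutely continuous law $\lambda$ on $[0,1]$.*

*(a) As $T\to\infty$, in the space of Radon measures on $\mathbb E$,*
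$$\eta_T:=\sum_{N\ge1}\frac1N\epsilon_{(T^{-1}\log N,\ T^{-1/4}\sqrt ND_N)}\Rightarrow\eta:=\sum_k\int_0^\infty\epsilon_{(t_k,\ r_k\xi_k(s))}\frac{ds}s.$$

*(b) For every $\ell>0$,*
$$\lim_{N\to\infty}\mathsf P_\lambda\Big[\max_{n\le N}\sqrt nD_n\le\ell(\log N)^{1/4}\Big]=\exp(-\kappa_1\ell^{-4}).$$

*(c) The limit in Theorem 2.1 satisfies $\mathsf P[\mathcal D>\ell]\sim\kappa_0\ell^{-4}$ as $\ell\to\infty$. In particular, the limiting empirical process is not Gaussian.*

*Proof.* Applying Proposition 2.1(b) on dyadic intervals gives, for $t_0,\rho>0$,
$$\limsup_{T\to\infty}\mathsf P\Big[\max_{N\le e^{t_0T}}|R(N)-R^H(N)|>\rho T^{1/4}\Big]\ll t_0\rho^{-4}H^{-4\delta}.\tag{3.10}$$
Part (b) follows from (3.10), Proposition 3.2(b) and $\kappa_1^H\to\kappa_1$.

For (a), let $f\ge0$ be continuous and supported in $[0,t_0]\times[2\varepsilon,\infty]$. Let $m_f$ be its modulus of continuity in the second variable. If $\rho\le\varepsilon$, then outside the event in (3.10),
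$$|\eta_T(f)-\eta_T^H(f)|\le m_f(\rho)\,\eta_T\big([0,t_0]\times[\varepsilon,\infty]\big).\tag{3.11}$$
By (2.5), the last factor has $\mathsf P$-expectation $O((1+t_0)\varepsilon^{-4})$ for $T\ge1$, so it is tight. Thus $\eta_T(f)-\eta_T^H(f)\to0$ in probability as $T\to\infty$ and then $H\to\infty$.

The same argument applies to the limit. We have $\mathsf E\,\eta([0,t_0]\times[\varepsilon,\infty])=\kappa_0t_0\varepsilon^{-4}$, so $\eta$ is Radon. By (3.9),
$$\mathsf P\Big[\sup_{t_k\le t_0}r_k\sup_s|\xi_k(s)-\xi_k^H(s)|>\rho\Big]\ll t_0\rho^{-4}H^{-4\delta}.$$
The analogue of (3.11) shows that $\eta^H(f)\to\eta(f)$ in probability. Proposition 3.2(a) and the converging together theorem give (a).

For (c), put $\mathcal D^H=\operatorname{osc}X^H(1,\cdot)$. By (2.7), for $0<\varepsilon<1$,
$$\mathsf P[|\mathcal D-\mathcal D^H|>\varepsilon\ell]\ll(\varepsilon\ell)^{-4}H^{-4\delta}.$$
By Proposition 3.2(c), every limit point of $\ell^4\mathsf P[\mathcal D>\ell]$ lies within $O(\varepsilon^{-4}H^{-4\delta})$ of the interval $[(1+\varepsilon)^{-4}\kappa_0^H,\ (1-\varepsilon)^{-4}\kappa_0^H]$. Let $H\to\infty$ and then $\varepsilon\to0$. The last assertion holds because the supremum of a continuous Gaussian process on a compact set has moments of all orders. ∎

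*Remark.* The ratio $\kappa_0/\kappa_1$ is the mean logarithmic time that a cluster spends above a level it exceeds. Its reciprocal plays the part of an extremal index.

As a check on the constants, take $\mathcal H=\{1\}$, for which $R^{\mathcal H}(N)=2|S_N(\alpha)|/(\pi\sqrt N)$. Here $\mathsf E|G_1|^4=4/3$ and $\int_0^\infty|\Phi_1(s)|^4\,ds/s=(\log2)/4$. Proposition 3.2(c) then recovers the tail $4\pi^{-2}(\log2)\ell^{-4}$ found by Jurkat and van Horne [15] for the limit of $|S_N|/\sqrt N$.

## 4. Proof of Proposition 2.1

Part (a) for $H=1$ follows from Lemma 2.1, so assume $2\le H\le N$. We first work with Gaussian weights. Put
$$M=N\sqrt H,\qquad z=\alpha+iM^{-2},\qquad\vartheta_h(z)=(h\operatorname{Im}z)^{1/4}\theta(hz),$$
and, for $|b_h|\le1$, let
$$\Sigma(y)=\sum_{h\sim H}b_he(hy)\vartheta_h(z).$$
Let $\mathcal A$ be the set of quadruples $\mathbf h$ with $h_i\sim H$ and $h_1+h_2=h_3+h_4$. Write
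$$F_{\mathbf h}=\vartheta_{h_1}\vartheta_{h_2}\overline{\vartheta_{h_3}\vartheta_{h_4}},\qquad\Pi=h_1h_2h_3h_4.$$
The polynomial $\Sigma^2$ has fewer than $2H$ frequencies, so $\sup|\Sigma|^4\le2H\int_0^1|\Sigma|^4dy$. Hence, for any bounded weight $W\ge0$ depending on $\alpha$,
$$\mathsf E\big[W\sup_y|\Sigma(y)|^4\big]\le2H\sum_{\mathbf h\in\mathcal A}\big|\mathsf E[WF_{\mathbf h}(z)]\big|.\tag{4.1}$$

When $H$ is small, the fourth moment is unbounded in $N$, and we need a weight that cuts off the cusps. For $U\ge1$, let $\varphi$ equal $1$ on $[3/4,U]$, vanish outside $(1/2,2U)$, and interpolate linearly in between. Set
$$W_U(z)=\sum_{\pm(a,q)\text{ primitive}}\varphi\big(Y(z;a,q)\big).$$
A planar lattice of covolume $1$ has boundedly many primitive vectors of length at most $\sqrt2$. Together with (2.2), this gives
$$\mathbf 1_{\{Y\le U\}}\le W_U\ll\mathbf 1_{\{Y<2U\}}.\tag{4.2}$$

**Lemma 4.1.** *Let $\chi$ be a non-principal character modulo $Q$. Let $F$ be a smooth function on $\mathbb H$ with $F(\gamma w)=\chi(d)F(w)$ for $\gamma\in\Gamma_0(Q)$. Suppose that, for every $\gamma\in\mathrm{SL}_2(\mathbb Z)$, both $F\circ\gamma$ and its Euclidean gradient are bounded by $1$ on $1/2\le\operatorname{Im}w\le2U$. Then, for $M\ge2$,*
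$$\int_0^1(FW_U)(\alpha+iM^{-2})\,d\alpha\ll Q^2U^{3/2}M^{-1/10}.$$

*Proof.* Suppose that $\gamma,\gamma'\in\mathrm{SL}_2(\mathbb Z)$ have bottom rows congruent to $v$ and $uv$ modulo $Q$, where $u$ is a unit. Then $\gamma'\gamma^{-1}$ has bottom row congruent to $(0,u)$. Thus $F_v=F\circ\gamma$ depends only on $v\in V_Q$, and $F_{uv}=\chi(u)F_v$. Consequently,
$$\sum_{v\in V_Q}F_v=0.\tag{4.3}$$

The term $q=0$ of $W_U$ vanishes. Unfold the other terms, writing $\alpha=a/q+tM^{-2}$ with $a$ taken modulo $q$ and $t\in\mathbb R$. Choose $\gamma=\left(\begin{smallmatrix}a&*\\q&d\end{smallmatrix}\right)\in\mathrm{SL}_2(\mathbb Z)$ with $0\le d<q$, and put $B=M/\sqrt{1+t^2}$. Then $\alpha+iM^{-2}=\gamma w$, where $w=-d/q+(i-t)B^2/q^2$. The integral becomes
$$\int_{\mathbb R}\frac{dt}{1+t^2}\;B^{-2}\sum_{\substack{0\le d<q\\\gcd(q,d)=1}}f_{(q,d)}\Big(\frac qB,\frac dB\Big),\tag{4.4}$$
where
$$f_v(x,y)=F_v\big(-y/x+(i-t)x^{-2}\big)\,\varphi(x^{-2}).$$
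Only the triangle $0\le y<x\le\sqrt2$ contributes. On it, $|f_v|\le1$, and $f_v$ vanishes for $x\le(2U)^{-1/2}$. The Lipschitz constant of $f_v$ is therefore $O((1+|t|)U^{3/2})$.

The sum in (4.4) has at most $2B^2$ non-zero terms. Hence the range $|t|>M^{1/10}$ contributes $O(M^{-1/10})$.

For $|t|\le M^{1/10}$, we have $B\gg M^{9/10}$. Cut the triangle along a square grid of mesh $M^{-1/5}$, and apply (1.1) to each piece dilated by $B$. For each class $v$,
$$B^{-2}\sum_{(q,d)\equiv v}f_v\Big(\frac qB,\frac dB\Big)=\frac6{\pi^2|V_Q|}\iint f_v+O\Big(U^{3/2}M^{-1/10}+M^{2/5}\frac{\log2B}B\Big).$$
The error is $O(U^{3/2}M^{-1/10})$. There are at most $Q^2$ classes, and the main terms cancel by (4.3). ∎

For large $H$ we count points instead. Let $\mathcal N_{\mathbf h}(B)$ be the number of $\mathbf n\in\mathbb Z^4$ with $\max|n_i|\le B$ and
$$h_1n_1^2+h_2n_2^2=h_3n_3^2+h_4n_4^2.$$

**Lemma 4.2.** *For $B\ge H$ and $\varepsilon>0$,*
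$$\sum_{\mathbf h\in\mathcal A}\mathcal N_{\mathbf h}(B)\ll_\varepsilon H^{3-1/1280}B^{2+\varepsilon}.$$

*Proof.* Let $\mathcal N^*(B)$ count the primitive zeros with $\max|n_i|\le B$ of a non-singular integral quadratic form $\mathcal Q$ in four variables. Heath-Brown [12, Theorem 2] proved that
$$\mathcal N^*(B)\ll_\varepsilon B^{2+\varepsilon},\tag{4.5}$$
uniformly in $\mathcal Q$.

Write $\Pi$ for the determinant of $\mathcal Q$, $\|\mathcal Q\|$ for the largest modulus of its coefficients, and $\operatorname{sq}(m)=\prod_{p^k\|m,\,k\ge2}p^k$. Browning and Heath-Brown [4, Theorem 1.1] proved that, if $\operatorname{sq}(\Pi)\le B^{1/20}$, then
$$\mathcal N^*(B)\ll_\varepsilon|\Pi B|^\varepsilon\operatorname{sq}(\Pi)^{1/4}\Big(\frac{\|\mathcal Q\|^4}{|\Pi|}\Big)^{5/8}\Big(B^{4/3}+\frac{B^2}{|\Pi|^{1/4}}\Big).\tag{4.6}$$
Here we have absorbed their Euler products into $|\Pi B|^\varepsilon$. For our forms, $\Pi=h_1h_2h_3h_4\asymp H^4\asymp\|\mathcal Q\|^4$, and
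$$\mathcal N_{\mathbf h}(B)=1+\sum_{k\le B}\mathcal N^*(B/k).$$

Suppose first that $\operatorname{sq}(\Pi)\le H^{1/40}$. Use (4.6) for $k\le\sqrt B$ and (4.5) for larger $k$. This gives
$$\mathcal N_{\mathbf h}(B)\ll B^\varepsilon\Big(H^{1/160}\big(B^{4/3}+B^2/H\big)+B^{3/2}\Big)\ll B^{2+\varepsilon}H^{-1/2},$$
which suffices since $|\mathcal A|\le H^3$.

For the other quadruples, observe that $\operatorname{sq}(\Pi)$ divides
$$\prod_i\operatorname{sq}(h_i)\prod_{i<j}\gcd(h_i,h_j)^2.$$
So one of the numbers $\operatorname{sq}(h_i)$ or $\gcd(h_i,h_j)$ exceeds $V=H^{1/640}$. There are $O(HV^{-1/2})$ integers $h\sim H$ with $\operatorname{sq}(h)>V$, and $O(H^2/V)$ pairs with greatest common divisor above $V$. Any three entries of $\mathbf h$ determine the fourth. Hence there are $O(H^{3-1/1280})$ such quadruples, and each has $\mathcal N_{\mathbf h}(B)\ll B^{2+\varepsilon}$ by (4.5). ∎

**Lemma 4.3.** *With $\delta_0=1/8000$, we have $\|\sup_y|\Sigma(y)|\|_*\ll H^{1-\delta_0}$.*

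*Proof.* **Case 1: $N<H^{150}$.** Expanding the theta series and integrating over $\alpha$ gives
$$0\le\mathsf EF_{\mathbf h}(z)\ll N^{-2}\sum_{m\ge1}e^{-(m-1)^2}\mathcal N_{\mathbf h}(mN).$$
Apply (4.1) with $W=1$ and Lemma 4.2. For $\varepsilon$ small enough,
$$\mathsf E\sup|\Sigma|^4\ll H^{4-1/1280}N^\varepsilon\ll H^{4-4\delta_0}.$$

**Case 2: $N\ge H^{150}$.** We treat the events $\{Y(z)\le2H\}$ and $\{Y(z)>2H\}$ separately.

*The event $Y(z)\le2H$.* Take $W=W_{2H}(z)$. By (2.4),
$$F_{\mathbf h}(\gamma w)=\chi_\Pi(d)F_{\mathbf h}(w),\qquad\gamma\in\Gamma_0(4\Pi).$$
For $\gamma\in\mathrm{SL}_2(\mathbb Z)$, the function $\theta_{h,\gamma}(w)=(cw+d)^{-1/2}\theta(h\gamma w)$ is holomorphic. By Lemma 2.1(a) and (c), for $\operatorname{Im}w\ge1/4$,
$$|\theta_{h,\gamma}(w)|\ll\Big(\frac{Y(w)}{\operatorname{Im}w}\Big)^{1/4}\ll1,$$
since $Y(w)\le\max(\operatorname{Im}w,1/\operatorname{Im}w)$. Cauchy's estimate gives $\theta_{h,\gamma}'(w)\ll1$ for $\operatorname{Im}w\ge1/2$. Also,
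$$F_{\mathbf h}(\gamma w)=\Pi^{1/4}(\operatorname{Im}w)\,\theta_{h_1,\gamma}\theta_{h_2,\gamma}\overline{\theta_{h_3,\gamma}\theta_{h_4,\gamma}}.$$
So $F_{\mathbf h}\circ\gamma$ and its gradient are $O(H^2)$ on $1/2\le\operatorname{Im}w\le4H$.

If $\Pi$ is not a square, Lemma 4.1 with $Q=4\Pi$ gives
$$\mathsf E[WF_{\mathbf h}]\ll H^{12}N^{-1/10}\le H^{-3}.$$

The number of quadruples with $\Pi$ a square is at most $\sum_{m\le4H^2}d_4(m^2)\ll H^{2+\varepsilon}$, where $d_4$ counts ordered factorizations into four factors. On the support of $W$, we have $Y(hz)\le hY(z)<8H^2$. Moreover, $Y(hz)=Y_{M/\sqrt h}(h\alpha)$. By Hölder's inequality and Lemma 2.1,
$$\mathsf E[W|F_{\mathbf h}|]\ll\max_{h\sim H}\mathsf E\big[Y(hz)\mathbf 1_{\{Y(hz)<8H^2\}}\big]\ll\log H.$$
Inserting both estimates into (4.1) and using (4.2), we obtain
$$\big\|\mathbf 1_{\{Y(z)\le2H\}}\sup|\Sigma|\big\|_4\ll H^{3/4+\varepsilon}.\tag{4.7}$$

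*The event $Y(z)>2H$.* The height is attained at a unique fraction $a/q$. For $h\sim H$ and $k=\gcd(h,q)$, the vector $(ha/k,q/k)$ is primitive, and
$$Y(hz;ha/k,q/k)=k^2Y(z)/h>1.$$
By (2.2), this number equals $Y(hz)$. Put $\sigma(q)=\sum_{k\mid q}k^{-1/2}$. Lemma 2.1(c) gives
$$\sup|\Sigma|\ll H^{-1/4}Y(z)^{1/4}\sum_{h<2H}\gcd(h,q)^{1/2}\ll H^{3/4}\sigma(q)Y(z)^{1/4}.\tag{4.8}$$
Expanding the sixth power shows that
$$\sum_{q\le x}\sigma(q)^6\le x\sum_{k_1,\dots,k_6}\frac{(k_1\cdots k_6)^{-1/2}}{\operatorname{lcm}(k_1,\dots,k_6)}=x\prod_p\big(1+O(p^{-3/2})\big)\ll x.$$

Let $u>0$ and $B=M/\sqrt u$. If $\sigma(q)^4Y(z;a,q)>u$, then $q<B\sigma(q)^2$ and $|q\alpha-a|<\sigma(q)^2/(M\sqrt u)$. The probability that this happens for some fraction is at most
$$\frac2{M\sqrt u}\sum_{q<B\sigma(q)^2}\sigma(q)^2\le\frac2{M\sqrt u}\sum_{q\ge1}\sigma(q)^6\min\Big(1,\frac{B^2}{q^2}\Big)\ll\frac B{M\sqrt u}=\frac1u.$$
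With (4.8), this yields $\|\mathbf 1_{\{Y(z)>2H\}}\sup|\Sigma|\|_*\ll H^{3/4}$. Adding (4.7) completes the proof. ∎

*Proof of Proposition 2.1.* (a) Let $K=\lceil H^{\delta_0/4}\rceil$ and $L=N/\sqrt K\ge1$. For $0\le j\le K$, choose a smooth function $\omega_j:\mathbb R\to[0,1]$ that is supported in $[-1,(j+1)/K]$, equals $1$ on $[0,j/K]$, and is non-increasing on $[0,\infty)$. We may arrange that its first two derivatives are $O(K^2)$.

Given $x\le N$, take $j=\lfloor Kx^2/N^2\rfloor$. The weights $\mathbf 1_{\{n\le x\}}$ and $\omega_j(n^2/N^2)$ differ, for $n\ge1$, only on an interval of length at most $L$. Partial summation and Lemma 2.1(b) give
$$S_x(h\alpha)=\frac12\sum_{n\in\mathbb Z}\omega_j(n^2/N^2)e(hn^2\alpha)+O\big(L^{1/2}Y_L(h\alpha)^{1/4}\big).\tag{4.9}$$
The bound on the error is independent of $x$ and has norm $O(N^{1/2}K^{-1/4})$.

For $h\sim H$, let $k_{j,h}$ be the Fourier transform of $s\mapsto\omega_j(sH/h)e^{2\pi s}$. That function is supported in $[-2,4]$, so $k_{j,h}(t)\ll K^2/(1+t^2)$. Fourier inversion at $s=hn^2/M^2$ gives
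$$\sum_{n\in\mathbb Z}\omega_j(n^2/N^2)e(hn^2\alpha)=N^{1/2}(H/h)^{1/4}\int_{\mathbb R}k_{j,h}(t)\,\vartheta_h(z+tM^{-2})\,dt.$$
Translation of $\alpha$ modulo $1$ preserves $\mathsf P$. For each $j$ and $t$, we may therefore apply Lemma 4.3 to the coefficients $b_h(H/h)^{1/4}k_{j,h}(t)$, which are $O(K^2/(1+t^2))$. Use Minkowski's inequality in $t$, sum over $j$, and add the errors in (4.9). The norm in (a) is
$$\ll N^{1/2}H\big(K^3H^{-\delta_0}+K^{-1/4}\big).$$
This proves (a) with $\delta=\delta_0/16$.

(b) Vaaler's approximation [22, Theorem 18] states that
$$\Big|\psi(u)+\sum_{h=1}^N\Omega\Big(\frac h{N+1}\Big)\frac{\sin2\pi hu}{\pi h}\Big|\le\frac1{2N+2}\sum_{|h|\le N}\Big(1-\frac{|h|}{N+1}\Big)e(hu).$$
Here $\Omega(t)=\pi t(1-t)\cot\pi t+t$, so that $0\le\Omega(t)\le1$ and $1-\Omega(t)\ll t$ on $(0,1)$. Put $u=n^2\alpha-y$ and sum over $n\le x\le N$. We obtain
$$|\Delta_x(y)-\Delta_x^H(y)|\le\frac12+\sum_{i=1}^2\Big|\sum_{h\le N}b_{i,h}e(-hy)S_x(h\alpha)\Big|.$$
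The coefficients depend only on $i,h,H,N$. They satisfy $b_{i,h}\ll1/N$ for $h<H$, and $b_{i,h}\ll1/h$ for $H\le h\le N$.

Apply (a) on dyadic blocks. The blocks below $H$ contribute $O(N^{-1/2}H^{1-\delta})$ to the norm, and the others contribute $O(N^{1/2}H^{-\delta})$. Since $H\le N$, this proves (b). ∎
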